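\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\newcommand{\C}{\mathbb C}
\newcommand{\I}{\mathbb I}
\newcommand{\HH}{\mathbb H}
\newcommand{\g}{\mathfrak g}
\newcommand{\Y}{\mathscr Y}
\newcommand{\Yi}{{}^\imath\mathscr Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
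\newcommand{\fL}{\mathfrak L}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fP}{\mathfrak P}
\newcommand{\bW}{\mathbf W}
\newcommand{\bb}{\mathbf b}
\newcommand{\bh}{\mathbf h}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\IC}{IC}

\begin{document}
\title[Geometric realization of twisted Yangians]{Geometric realization and simple modules of twisted Yangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an action of the twisted Yangian of every split symmetric pair of type $\mathsf{ADE}$ on the equivariant homology of $\sigma$-quiver varieties, the moduli spaces of orthogonal instantons on ALE spaces. The Drinfeld generators act by Hecke correspondences and tautological classes. In top degree this proves a conjecture of Y.~Li for these varieties. We then show that these classes generate the graded convolution algebra. As applications, we obtain a Deligne--Langlands type classification of the simple modules that occur in restrictions of finite-dimensional Yangian modules, and we express the branching multiplicities of standard modules through intersection cohomology.
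\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Background}
Let $\g$ be a simple Lie algebra of type $\mathsf{ADE}$ and $\Y$ its Yangian. Much of what is known about finite-dimensional $\Y$-modules comes from quiver varieties. By the work of Nakajima \cite{Nak01} and Varagnolo \cite{Var00}, the Drinfeld generators act on their homology by Hecke correspondences, and simple modules of the convolution algebra remain simple over $\Y$. The composition multiplicities of standard modules are therefore stalks of intersection cohomology complexes. This is the counterpart of the Deligne--Langlands theory of affine Hecke algebras \cite{KL87,CG97}.

Twisted Yangians are coideal subalgebras of $\Y$ attached to symmetric pairs. For classical pairs they have long been studied through the reflection equation \cite{Ols92,Mol07,GRW17}. For the split pair $(\g,\mathfrak k)$, an algebra $\Yi$ was defined by a Drinfeld presentation in \cite{LWZ25}. Lu \cite{Lu26} embedded $\Yi$ in $\Y$ and found the leading terms of its generators; see \cite{HL26,Reg26} for later developments. These results give a restriction functor and a notion of boundary $q$-character. They do not say how a restricted module decomposes.

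The geometry that should answer this question was proposed by Y.~Li \cite{Li19}. He studied the fixed loci of certain involutions $\sigma$ of quiver varieties and showed that their stable envelopes solve the reflection equation. He also conjectured that $\mathrm U(\mathfrak k)$ maps to the top homology of the associated Steinberg variety. Nakajima \cite{Nak25} described these $\sigma$-quiver varieties as moduli spaces of instantons for classical groups, and identified the resulting coideal subalgebras in examples. A realization of Drinfeld generators by convolution is known for Steinberg varieties of type $\mathsf C$ \cite{SY26}. A different approach, through orientifold KLRW algebras, is developed in \cite{SSX26} for involutions without fixed vertices, which excludes the split pairs.

\subsection{The problems}
We address the following problems for all split pairs of type $\mathsf{ADE}$:
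\begin{enumerate}
\item realize the Drinfeld generators of $\Yi$ by correspondences on $\sigma$-quiver varieties,
\item decide whether these correspondences generate the convolution algebra,
\item parametrize the simple constituents of restricted $\Y$-modules and find their multiplicities.
\end{enumerate}

\subsection{Hecke correspondences}
Let $\Gamma\subset\mathrm{SL}_2(\C)$ be the finite group attached to $\g$, and let $\Sigma$ be the minimal resolution of $\C^2/\Gamma$. An orthogonal representation $W$ of $\Gamma$ defines a $\sigma$-quiver variety $X$, which parametrizes framed orthogonal bundles on $\Sigma$. It has a projective morphism to an affine cone $X_0$, with central fiber $\fL$ and Steinberg variety $Z=X\times_{X_0}X$. Orthogonal Hecke modifications along the $i$-th exceptional curve form a smooth correspondence $\fP_i\subset Z$. We write $\HH$ for equivariant Borel--Moore homology with $\hbar=1$.

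\begin{alphatheorem}[Theorem \ref{thm:action}]\label{A}
There is an algebra homomorphism $\Yi\to\HH(Z)/\mathrm{torsion}$ that sends $h_i(u)$ to a ratio of tautological Chern polynomials and $b_{i,r}$ to $\pm c_1(\cL)^r\cap[\fP_i]$. The classes $\pm[\fP_i]$ define an algebra homomorphism $\mathrm U(\mathfrak k)\to H_{\mathrm{top}}(Z)$.
\end{alphatheorem}

The second assertion is Li's conjecture for split pairs and orthogonal framings. The link with \cite{Lu26} is direct. After one diagonalizes Lu's formula for $h_{i,1}$, the generators $b_{i,r}$ take exactly the form given by torus localization on $\fP_i$.

\subsection{Generators of the convolution algebra}
Specializing the equivariant parameters leads to graded orthogonal bundles on $\Sigma$. They form a smooth stack $\cX$, proper over a stack $\cX_0$ with finitely many points.

\begin{alphatheorem}[Theorem \ref{thm:gen}]\label{B}
The convolution algebra of $\cX\to\cX_0$ is generated by Hecke correspondences and tautological classes.
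\end{alphatheorem}

This is the main step. In \cite{Nak01}, simplicity is deduced from the highest weight component of the quiver variety, which is a point. A $\sigma$-quiver variety has no such component. We argue in two stages instead. First we remove, by Hecke modifications, all bundles with a simple quotient of positive degree. This follows the inductions of Lusztig \cite{Lus91} and Nakajima. Then we show that each remaining bundle acquires a Lagrangian subbundle of a fixed type once a trivial bundle is added. This reduces the problem to an analogue of the tensor product variety of \cite{Nak01b}.

\subsection{Simple modules}
The algebra $\Yi$ is graded by the root lattice modulo $2$, and we consider graded modules. A \emph{parameter} $\bW$ is a $\C$-graded orthogonal representation of $\Gamma$ without invariants, together with a choice of parity. It defines a standard module $M(\bW)=H_*(\fL^a)$ and an elementary abelian $2$-group $A(\bW)$. For a character $\rho$ of $A(\bW)$, let $L(\bW,\rho)$ be the multiplicity space of $\IC(\bW,\rho)$ in the direct image of the constant sheaf of $\cX$.

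\begin{alphatheorem}[Theorem \ref{thm:simple}]\label{C}
The nonzero $L(\bW,\rho)$ are simple, pairwise non-isomorphic graded $\Yi$-modules. They are exactly the simple constituents of restrictions of finite-dimensional $\Y$-modules. Moreover,
\[
[M(\bW):L(\bW',\rho')]=\sum_k\dim H^k\big(i_{\bW}^!\IC(\bW',\rho')\big).
\]
The restriction of a standard $\Y$-module has the same composition factors as $M(\bW_+\oplus\bW_+^*)$, where $\bW_+$ records its Drinfeld polynomials.
\end{alphatheorem}

The theorem is uniform and includes $\mathsf E_6$, $\mathsf E_7$ and $\mathsf E_8$. The passage from Theorem \ref{B} to Theorem \ref{C} uses Ginzburg's method \cite[Chapter 8]{CG97}.

\subsection{Future directions}
Three questions are not settled here. First, we treat neither symplectic framings nor non-split pairs, so those cases of Li's conjecture remain. Second, Theorem \ref{C} says nothing about modules that do not occur in restrictions from $\Y$, such as modules containing spin representations of $\mathfrak k$. We expect symplectic framings to account for these. Third, we give no combinatorial algorithm for the stalks in Theorem \ref{C}, and no combinatorial list of the $\rho$ with $L(\bW,\rho)\ne0$.

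\subsection{Organization}
Section \ref{sec:alg} recalls the algebras and diagonalizes the embedding $\Yi\to\Y$. Section \ref{sec:var} introduces the varieties and correspondences. Section \ref{sec:split} treats framings with a Lagrangian subrepresentation. Section \ref{sec:gen} proves Theorem \ref{B}, and Section \ref{sec:simple} proves Theorems \ref{A} and \ref{C}.

\section{Yangians and twisted Yangians}\label{sec:alg}
Let $C=(c_{ij})_{i,j\in\I}$ be the Cartan matrix of $\g$, let $Q$ be the root lattice, and put $\bar Q=Q/2Q$. Fix an orientation of the Dynkin diagram. Homology has complex coefficients, and $H_*$ denotes Borel--Moore homology.

\subsection{Definitions}
We normalize the Drinfeld generators of $\Y$ as in \cite{Lu26}. Set $\xi_i(u)=1+\sum_r\xi_{i,r}u^{-r-1}$, $x_i^\pm(u)=\sum_rx_{i,r}^\pm u^{-r-1}$ and $\tilde\xi_{i,1}=\xi_{i,1}-\frac12\xi_{i,0}^2$. Then
\begin{gather}
[\tilde\xi_{i,1},x^\pm_{j,r}]=\pm c_{ij}x^\pm_{j,r+1},\qquad [x_i^+(z),x_{j,0}^-]=\delta_{ij}(\xi_i(z)-1),\label{y1}\\
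(u-z-1)\,\xi_i(u)x_i^+(z)-(u-z+1)\,x_i^+(z)\xi_i(u)=-[\xi_i(u),x^+_{i,0}].\label{y2}
\end{gather}

The twisted Yangian $\Yi$ has generators $h_{i,2r+1}$ and $b_{i,r}$ for $i\in\I$, $r\ge0$. With $h_{i,-1}=1$ and $h_{i,2r}=0$, the relations are $[h_{i,r},h_{j,s}]=0$ and
\begin{gather}
[h_{i,r+1},b_{j,s}]-[h_{i,r-1},b_{j,s+2}]=c_{ij}\{h_{i,r-1},b_{j,s+1}\}+\tfrac14c_{ij}^2[h_{i,r-1},b_{j,s}],\label{t1}\\
[b_{i,r+1},b_{j,s}]-[b_{i,r},b_{j,s+1}]=\tfrac12c_{ij}\{b_{i,r},b_{j,s}\}-2\delta_{ij}(-1)^sh_{i,r+s+1},\notag\\
[b_{i,0},b_{j,0}]=0\quad(c_{ij}=0),\qquad [b_{i,0},[b_{i,0},b_{j,0}]]=-b_{j,0}\quad(c_{ij}=-1).\label{serre}
\end{gather}
The relations \eqref{serre} present the fixed subalgebra $\mathfrak k$ of the Chevalley involution \cite{Ber89}. Put $h_i(u)=1+\sum_rh_{i,2r+1}u^{-2r-2}$. The cases $r=0,2$ of \eqref{t1} give
\begin{equation}\label{t2}
[h_{i,1},b_{j,s}]=2c_{ij}b_{j,s+1},\qquad [h_{i,3}-\tfrac12h_{i,1}^2,b_{i,s}]=4b_{i,s+3}+4b_{i,s+1}.
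\end{equation}

We grade $\Yi$ by $\bar Q$, with $\deg b_{i,r}=\alpha_i$ and $\deg h_{i,r}=0$. A $\Y$-module is graded by its weights, and we allow any shift of this grading. By Clifford theory, a finite-dimensional simple graded module is a direct sum of simple ungraded modules that differ by the automorphisms $b_{i,r}\mapsto\pm b_{i,r}$.

\begin{thm}[{\cite[Theorems B and C]{Lu26}}]\label{thm:lu}
There is an embedding $\Yi\to\Y$ with
\[
b_{i,0}=x_{i,0}^+-x_{i,0}^-,\qquad h_{i,1}=2\tilde\xi_{i,1}+\sum_{\alpha>0}(\alpha,\alpha_i)(x_\alpha^+)^2,
\]
where the $x_\alpha^+\in\g$ are root vectors. The series $h_i(u)-\xi_i(u)\xi_i(-u)$ has only components of positive weight.
\end{thm}

\subsection{Diagonalization}
Take a finite-dimensional $\Y$-module over a field $\Bbbk\supset\C$ and an indeterminate $s$. Let $V$ be the module over $\Bbbk(s)$ obtained by the shift $u\mapsto u-s$. The currents act on $V$ by rational functions with poles in $s+\bar\Bbbk$. We write $\oint$ for the sum of the residues at the points of $s+\bar\Bbbk$.

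\begin{lem}\label{lem:fold}
There is an automorphism $g$ of the $\bar Q$-graded space $V$ such that
\begin{equation}\label{fold}
g^{-1}h_i(u)g=\xi_i(u)\xi_i(-u),\qquad
g^{-1}b_{i,r}g=\oint\frac{2z^{r+1}}{2z-1}\,\xi_i(-z)x_i^+(z)\,dz-(-1)^rx_{i,r}^-.
\end{equation}
\end{lem}
\begin{proof}
Grade $\End V$ by the height of weights. Put $\tilde h_j=\sum_i(C^{-1})_{ji}h_{i,1}$ and $H=\sum_j\tilde h_j$. By Theorem \ref{thm:lu}, $H=H_0+H_2+\cdots$ has weights in $2Q$, with $H_2=\sum_j(x_{j,0}^+)^2$ and $[H_0,x_{j,r}^\pm]=\pm2x^\pm_{j,r+1}$.

On the weight space $V_\mu$, the coefficient of $u^{-2n}$ in $\log\xi_i(u)\xi_i(-u)$ is
\begin{equation}\label{lead}
2(\mu,\alpha_i)s^{2n-1}+\text{lower powers of }s.
\end{equation}
Hence $\ad H_0$ is invertible in every nonzero height. So there is a unique $g=1+g_2+\cdots$ with $Hg=gH_0$, and it has weights in $2Q$. The series $g^{-1}h_i(u)g$ commutes with $H_0$, so it equals its part of height zero. This is the first formula.

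From now on conjugate all elements of $\Yi$ by $g$. Let $y$ be the component of $b_{i,0}$ of weight $\beta$, and put $D=\frac12\ad\tilde h_i$. By \eqref{t2}, $y$ is killed by $\ad\tilde h_j$ for $j\ne i$ and by $\ad(h_{i,3}-\frac12h_{i,1}^2)-4D^3-4D$. Compare top powers of $s$ using \eqref{lead}. If $y\neq0$, then $\beta=n\alpha_i$ with $n=n^3$. Since $n$ is odd, only $\beta=\pm\alpha_i$ occur.

The component of weight $-\alpha_i$ is $-x_{i,0}^-$. The other one is $x_{i,0}^+-[x_{i,0}^-,g_2]$. The equation $[H_0,g_2]=-H_2$ gives
\[
g_2=-\sum_j\oint\!\!\oint\frac{x_j^+(z_1)x_j^+(z_2)}{2(z_1+z_2)}\,dz_1dz_2 .
\]
By \eqref{y1} and Cauchy's formula,
\[
x_{i,0}^+-[x_{i,0}^-,g_2]=\tfrac12\oint\{\xi_i(-z),x_i^+(z)\}\,dz .
\]
By \eqref{y2} at $u=-z$, the integrand may be replaced by $\frac{4z}{2z-1}\xi_i(-z)x_i^+(z)$. This proves the second formula for $r=0$. Applying $D^r$ gives the general case.
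\end{proof}

\section{\texorpdfstring{$\sigma$}{sigma}-quiver varieties}\label{sec:var}
\subsection{Bundles on the minimal resolution}\label{sec:mckay}
Let $C_i\subset\Sigma$ for $i\in\I$ be the exceptional curves, and let $\Sigma^\circ$ be their complement. The group $\C^*$ acts by dilations, and $\hbar$ denotes the weight of the symplectic form. After passing to a finite cover of $\C^*$, we linearize $\cS_i=\cO_{C_i}(-1)$ so that its square is the normal bundle of $C_i$.

We use the McKay correspondence in the following form \cite{KV00,VdB04}. The sum $\cR=\cO\oplus\bigoplus_i\cR_i$ of the tautological bundles is globally generated, and $\cR^*$ is a tilting bundle. The functor $R\Hom(\cR^*,-)$ sends $\cS_i$ to a simple module, whose projective cover corresponds to $\cR_i^*$. Since $H^2(\Sigma,-)=0$, we have
\begin{equation}\label{gg}
H^1(\Sigma,E)=0\ \Longrightarrow\ H^1(\Sigma,\mathcal G\otimes E)=0\quad\text{for every globally generated bundle }\mathcal G.
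\end{equation}

Call a bundle $E$ \emph{admissible} if $H^1(\Sigma,E)=H^1(\Sigma,E^*)=0$. Then $E|_{C_i}$ is a sum of line bundles of degrees $0$ and $\pm1$. A representation $W$ of $\Gamma$ gives a bundle $\cF_W$ on $\Sigma^\circ$. It has a largest admissible extension $F$ to $\Sigma$, which is a sum of summands of $\cR^*$. The admissible extensions of $\cF_W$ are the subsheaves $E\subset F$ such that $F/E$ is filtered by the $\cS_i$. They all have the same global sections as $\cF_W$. Under $\Hom(\cR^*,-)$ they correspond to the submodules of $\Hom(\cR^*|_{\Sigma^\circ},\cF_W)$ that contain $H^0(\Sigma^\circ,\cF_W)$.

For an equivariant family $E$, set
\[
\chi_i(E)=R\Hom(E,\cS_i),\qquad c_i(E;u)=e(\chi_i(E)\otimes\C_u),
\]
where $e$ is the Euler class and $\C_u$ is a line of weight $u$. Serre duality on $C_i$ gives
\begin{equation}\label{dual}
\chi_i(E^*)=\chi_i(E)^*\otimes\C_{-\hbar}[-1],\qquad c_i(E^*;u)\,c_i(E;\hbar-u)=(-1)^{\rk\chi_i(E)}.
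\end{equation}
We have $R\Hom(\cS_i,\cS_i)=\C\oplus\C_{-\hbar}[-2]$. So if $U\subset E$ has quotient $\cS_i\otimes\cL$, where $\cL$ is a line bundle on the base with $z=c_1(\cL)$, then
\begin{equation}\label{change}
c_i(U;u)=\frac{c_i(E;u)}{(u-z)(u-z-\hbar)}.
\end{equation}

\subsection{Quiver varieties}
Let $\bar\Sigma=\Sigma\cup\ell_\infty$ be the orbifold compactification, with $\ell_\infty=[\mathbb P^1/\Gamma]$. A \emph{framing} of a bundle $\mathcal G$ is an isomorphism $\mathcal G|_{\ell_\infty}\cong W\otimes\cO$. For a framed bundle,
\begin{equation}\label{van}
H^0(\mathcal G(-\ell_\infty))=H^2(\mathcal G(-\ell_\infty))=0,\qquad H^1(\bar\Sigma,\mathcal G(-\ell_\infty))\twoheadrightarrow H^1(\Sigma,\mathcal G).
\end{equation}
These follow from the cohomology of line bundles on $\mathbb P^1$ and Serre duality.

Let $\fM(W)$ be the moduli space of framed bundles with $H^1(\bar\Sigma,E(-\ell_\infty))=0$. These bundles are admissible. By \cite{KN90,Nak07}, $\fM(W)$ is the disjoint union, over all dimension vectors $v$, of the quiver varieties of type $\g$ whose framing dimensions $w_i$ are the multiplicities in $W$. The projective morphism $\pi$ to the affine quiver variety identifies two framed bundles exactly when they are isomorphic off the exceptional curves. The central fiber consists of the admissible $E\subset F$, and $v$ is the class of $F/E$. In this dictionary $\chi_i$ is the tautological complex, of rank $w_i-\sum_jc_{ij}v_j$. Nakajima's Hecke correspondence is $\{E\supset U:E/U\cong\cS_i\}$.

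For a torus $T$ acting on the framing, put $\HH(-)=H_*^{T\times\C^*}(-)/(\hbar-1)$. This is a $\C[\mathfrak t]$-module. We write $\HH(-)_\loc$ for its localization and $\HH(-)_a$ for its specialization at $a\in\mathfrak t$. From now on $\hbar=1$.

\begin{thm}[\cite{Nak01,Var00}]\label{thm:var}
Let $T$ be a maximal torus of $\mathrm{GL}(W_+)^\Gamma$, and let $\fL_+\subset\fM(W_+)$ be the central fiber. Put $\eta_i=(-1)^{\sum_{j\to i}v_j}$. Then $\Y$ acts on $\HH(\fM(W_+))$ and on $\HH(\fL_+)$ as follows:
\begin{itemize}
\item $\xi_i(u)$ acts by $c_i(u+1)/c_i(u)$;
\item $x_{i,r}^+$ acts by $\eta_iz^r$ on the Hecke correspondence, from $U$ to $E$;
\item $x_{i,r}^-$ acts by $(-1)^{\rk\chi_i+1}\eta_iz^r$ on the Hecke correspondence, from $E$ to $U$.
\end{itemize}
The homology of $\fL_+$ is even, so $\HH(\fL_+)$ is free. Each standard module $\HH(\fL_+)_a$ is generated by $[F]$ under the $x^-_{i,r}$. Every finite-dimensional simple $\Y$-module is a quotient of a standard module.
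\end{thm}

\subsection{Orthogonal bundles}
Now let $W$ be orthogonal. The \emph{$\sigma$-quiver variety} $X\subset\fM(W)$ is the fixed locus of $E\mapsto E^*$. This involution agrees with the one of \cite{Li19} for the split pair; see \cite{Nak25}. Thus $X$ is a smooth symplectic variety that parametrizes framed orthogonal bundles. Put
\[
X_0=\pi(X),\qquad \fL=\pi^{-1}(0)\cap X,\qquad Z=X\times_{X_0}X,
\]
and let $T$ be a maximal torus of $\mathrm O(W)^\Gamma$. For $a\in\mathfrak t$, a superscript $a$ denotes the zero locus of $(a,1)\in\mathrm{Lie}(T\times\C^*)$.

Dilations retract the smooth varieties $X$ and $X^a$ onto the projective varieties $\fL$ and $\fL^a$. Hence the homology of $\fL$ and $\fL^a$ is pure. In particular $\HH(\fL)$ is free, and $\HH(\fL)_a\cong H_*(\fL^a)$ by localization.

For $(E,E')\in Z$, let $\epsilon(E,E')\in\bar Q$ have as its $j$-th coordinate the length of $E/(E\cap E')$ at the generic point of $C_j$, modulo $2$. This is the parity of the relative position of two self-dual lattices. So it is locally constant in families, and $\epsilon(E,E'')=\epsilon(E,E')+\epsilon(E',E'')$.

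A \emph{parity} is a function $\beta:\fL\to\bar Q$ with $\beta(E)-\beta(E')=\epsilon(E,E')$. Fix one. Through the retraction it extends to a locally constant function on $X$, and the same identity holds on $Z$. Put $\theta_i=(-1)^{\beta_i+\sum_{j\to i}\beta_j}$. Another parity changes each $\theta_i$ by a constant sign.

\subsection{Hecke correspondences}
Let $\fP_i\subset Z$ consist of the pairs $(E,E')$ with $E/(E\cap E')\cong\cS_i$. Define the line bundle $\cL$ on $\fP_i$ by $E/(E\cap E')=\cS_i\otimes\cL$.

\begin{lem}\label{lem:hecke}
The fiber of $\fP_i$ over $E$ is $\mathbb P\Hom(E,\cS_i)$. Exchanging $E$ and $E'$ preserves $\fP_i$ and inverts $\cL$. The variety $\fP_i$ is smooth, and the relative tangent complex of the first projection has class
\begin{equation}\label{tan}
\chi_i(E)\otimes\cL-\cO+\cL^2\otimes\C_{-\hbar}.
\end{equation}
In particular $\dim\fP_i=\dim X$.
\end{lem}
\begin{proof}
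Since $E|_{C_i}$ has no summand of degree less than $-1$, a nonzero map $E\to\cS_i\otimes\cL$ is onto. Let $U$ be its kernel. The dual line subbundle $\ell\subset E|_{C_i}$ has degree $1$. It is isotropic, also in families, because $\Hom(\ell^2,\cO_{C_i})=0$.

Hence $U^*/U$ is a rank two bundle on $C_i$ with a nondegenerate quadratic form, and $E/U$ is one of its two isotropic lines. The other one is $\cS_i\otimes\cL^{-1}$. Its preimage $E'\subset U^*$ is the required orthogonal bundle. It lies in $X$ because $R\Gamma(\cS_i)=0$.

So $\fP_i$ parametrizes framed orthogonal bundles with a parabolic structure $\ell$ along $C_i$. These are unobstructed by \eqref{van}. The relative tangent complex is $R\Gamma(C_i,\ell^{-1}\otimes\ell^\perp/\ell)$, with $\ell^{-1}=\cS_i\otimes\cL$. As $R\Gamma(\cS_i^2)=\C_{-\hbar}[-1]$, its class is \eqref{tan}. This has rank zero, since $\rk\chi_i(E)=0$ by \eqref{dual}.
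\end{proof}

Correspondences act from the second factor to the first. With $z=c_1(\cL)$ and $\theta_i$ evaluated on the first factor, define the following elements of the convolution algebra $\HH(Z)$:
\begin{equation}\label{ops}
\bh_i(u)=\frac{c_i(E;u+1)}{c_i(E;u)},\qquad \bb_{i,r}=\theta_i\,z^r\cap[\fP_i].
\end{equation}
By \eqref{dual}, $\bh_i(u)$ is even in $u$.

\begin{thm}\label{thm:action}
Let $W$ be any orthogonal representation of $\Gamma$.
\begin{enumerate}
\item The elements \eqref{ops} define an algebra homomorphism $\Yi\to\HH(Z)/\mathrm{torsion}$, and they make $\HH(\fL)$ a graded $\Yi$-module.
\item The classes $\theta_i[\fP_i]$ define an algebra homomorphism $\mathrm U(\mathfrak k)\to H_{\mathrm{top}}(Z)$.
\end{enumerate}
\end{thm}
The proof is completed in \S\ref{sec:pfA}.

\section{Split framings}\label{sec:split}
\subsection{Statement}
In this section $W=W_+\oplus W_+^*$, with both summands isotropic, and $T\subset\mathrm{GL}(W_+)^\Gamma$. Let $F$ be the largest admissible extension of $\cF_{W_+}$. Let $\lambda\cong\C^*\subset T$ be the group of scalars on $W_+$. Then $X^\lambda\cong\fM(W_+)$ through $E_+\mapsto E_+\oplus E_+^*$. We choose the parity with $\beta(F\oplus F^*)=0$, so that $\beta=v\bmod2$ on $X^\lambda$.

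The attracting set of $E_+\oplus E_+^*$ is the vector space $H^1(\bar\Sigma,\wedge^2E_+(-\ell_\infty))$ of framed orthogonal extensions of $E_+^*$ by $E_+$. Let $\cE\subset X$ be this space for $E_+=F$. Put
\[
\tilde\cE=X\times_{X_0}\cE,\qquad \Delta=\HH(\tilde\cE).
\]

\begin{prop}\label{prop:split}
\begin{enumerate}
\item The operators \eqref{ops} make $\HH(X)_\loc$ a graded $\Yi$-module, isomorphic to the restriction of the $\Y$-module $\HH(\fL_+)_\loc$.
\item The $\C[\mathfrak t]$-module $\Delta$ is free, and $\Delta_\loc=\HH(X)_\loc$. For every $a\in\mathfrak t$, the $\Yi$-module $\Delta_a\cong H_*(\tilde\cE^a)$ is generated by $[\cE^a]$.
\item The modules $\Delta_a$ and $\HH(\fL)_a$ have the same graded composition factors as the restriction of $\HH(\fL_+)_a$.
\end{enumerate}
\end{prop}

\subsection{Proof of Proposition \ref{prop:split}(1)}
We restrict to $X^\lambda$, which is an isomorphism after localization. By \eqref{dual}, $\bh_i(u)$ restricts to $\xi_i(u)\xi_i(-u)$.

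The fixed locus $\fP_i^\lambda$ consists of two copies of Nakajima's correspondence $\{E_+\supset U\}$. Write $E_+/U=\cS_i\otimes\cL$ and $z=c_1(\cL)$. In the first copy, the first factor is $E_+\oplus E_+^*$ and the tautological line bundle is $\cL$. In the second copy, the first factor is $U\oplus U^*$ and the tautological line bundle is $\cL^{-1}$. The moving parts of \eqref{tan} on the two copies have Euler classes
\[
e_+=(2z-1)\,c_i(E_+^*;z),\qquad e_-=-(2z+1)\,c_i(U;-z).
\]
By the localization formula, the two copies contribute with the coefficients $1/e_+$ and $1/e_-$.

Let $\Theta(E_+)$ be the inverse Euler class of the repelling normal bundle $H^1(\bar\Sigma,\wedge^2E_+^*(-\ell_\infty))$. The sheaf $\wedge^2U^*/\wedge^2E_+^*$ is the tensor product of $U^*/E_+^*=\cS_i\otimes\cL^{-1}$ with the kernel of $U^*|_{C_i}\to\cS_i\otimes\cL^{-1}$. Its cohomology has class $\chi_i(U)\otimes\cL^{-1}+\cL^{-2}\otimes\C_{-\hbar}$. Hence $\Theta(U)/\Theta(E_+)=e_-$.

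Now multiply the restriction map by $\Theta$. The second copy then has coefficient $1$. By \eqref{dual} and \eqref{change}, the first has coefficient
\[
\frac1{e_+e_-}=(-1)^{\rk\chi_i+1}\,\frac{2z}{2z-1}\,\xi_i(-z),
\]
with $\xi_i$ evaluated at $E_+$. Put $\zeta_i(v)=(-1)^{v_i+\rk\chi_i+1}$. Comparison with Theorem \ref{thm:var} gives
\begin{equation}\label{locb}
\bb_{i,r}=\zeta_i\Big(\oint\frac{2z^{r+1}}{2z-1}\,\xi_i(-z)x_i^+(z)\,dz+(-1)^rx_{i,r}^-\Big).
\end{equation}

The ratio $\zeta_i(v+\alpha_j)/\zeta_i(v)$ is symmetric in $i$ and $j$, and it equals $-1$ for $i=j$. So there is a function $\zeta(v)=\pm1$ with $\zeta(v+\alpha_i)=\zeta_i(v)\zeta(v)$. Conjugation by $\zeta$ turns \eqref{locb} into the second formula of \eqref{fold}. Finally, the equivariant parameter of $\lambda$ acts on $\HH(\fL_+)_\loc$ as a shift of the spectral parameter. So Lemma \ref{lem:fold} applies and proves (1).

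\subsection{Proof of Proposition \ref{prop:split}(2) and (3)}
The map $\cE\to X_0$ is injective. Indeed, a framed isomorphism off the exceptional curves preserves the subbundle $F$. The difference of the two extension classes then comes from the first local cohomology of $\wedge^2F$ along the exceptional curves. That space is dual to $H^1(\Sigma,\wedge^2F^*)$, which vanishes because $F^*$ is globally generated. The map is also equivariant for a contracting action, so it is finite. We may therefore regard $\tilde\cE$ as a closed subset of $X$.

If $E\in\tilde\cE$, then $\pi(E)$ flows to $0$ under $\lambda$. So $E$ flows to $E_+\oplus E_+^*$ for some $E_+\in\fL_+$. Conversely, an extension of $E_+^*$ by such an $E_+$ lies in $\tilde\cE$, as one sees by pushing out along $E_+\subset F$. Thus $\tilde\cE$ is the union of vector bundles over the parts $\fL_+(v)$ of $\fL_+$.

Here $F/E_+$ is the image of $F$ in the quotient of the largest extension by $E$, so its length is lower semicontinuous. Hence the union of the pieces with $\sum_iv_i\le n$ is closed. This filters $\Delta$ by submodules over $\C[\mathfrak t]$, with $\operatorname{gr}\Delta=\HH(\fL_+)$. So $\Delta$ is free. It embeds in $\HH(X)_\loc$ and spans it, since $\tilde\cE$ contains all fixed points. By (1), it is a $\Yi$-module.

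A class in the $n$-th step of the filtration restricts to zero on the components of $X^\lambda$ with $\sum v_i>n$. On those with $\sum v_i=n$, its restriction is its leading term times $\Theta^{-1}$. So by \eqref{locb}, $\bb_{i,r}$ raises the filtration by one and induces $\pm x^-_{i,r}$ on $\operatorname{gr}\Delta$. The same holds after specialization at $a$. Theorem \ref{thm:var} now shows that $[\cE]$ generates $\Delta_a$. This class specializes to a nonzero multiple of $[\cE^a]$, which proves (2).

The modules $\Delta$, $\HH(\fL)$ and $\HH(\fL_+)$ are free and have isomorphic localizations. So every element of $\Yi$ has the same traces on their graded pieces, and this persists at $a$. This proves (3).\qed

\section{Generators of the convolution algebra}\label{sec:gen}
\subsection{Graded orthogonal bundles}
From now on, a bundle on $\Sigma$ is \emph{graded} if it is equivariant for the diagonalizable group with character group $\C$, acting by dilations so that $\hbar$ has degree $1$. Only finitely many degrees matter in each statement, so this group can be replaced by a torus. Points of $X^a$ give graded bundles.

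Fix a function $\nu:\C\to\mathbb N$. Let $\cX'$ be the stack of graded admissible orthogonal bundles with $\dim H^0(\Sigma,E)_n=\nu(n)$. Sending $E$ to $H^0(\Sigma,E)$ maps $\cX'$ to the stack of flat families of graded orthogonal reflexive modules on $\C^2/\Gamma$. Let $\cX_0'$ be the image.

A graded orthogonal bundle on $\Sigma^\circ$ extends to a $\Gamma$-equivariant graded bundle on $\C^2$. So it has the form $\cF_\bW$ for a graded orthogonal representation $\bW=(W,a)$. Its automorphism group is an extension of $\Aut\bW$ by a unipotent group. The function $\nu$ fixes $\dim W$ and bounds the degrees, so $\cX_0'$ has finitely many points. The fiber over $\bW$ is $\fL^a$, and it is unchanged if trivial representations are added to $\bW$. The modules $\Hom(\cR^*,E)$ are determined by a bounded range of degrees, so both stacks are quotient stacks of finite type.

\begin{lem}\label{lem:proper}
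The stack $\cX'$ is smooth, and $\cX'\to\cX_0'$ is representable and proper.
\end{lem}
\begin{proof}
Smoothness holds because $H^2(\Sigma,-)=0$. Representability holds because an automorphism of $E$ is determined on $\Sigma^\circ$.

For properness, take a point of $\cX_0'$ over a discrete valuation ring, with associated bundle $\cF$ on $\Sigma^\circ$. Take also an admissible orthogonal extension $E$ of its generic fiber. The module $\Hom(\cR^*,E)$ has a unique saturated extension to a submodule of $\Hom(\cR^*|_{\Sigma^\circ},\cF)$. Its special fiber contains all sections of the special fiber of $\cF$, because $\nu$ is constant. By \S\ref{sec:mckay}, $E$ extends uniquely to a family of admissible bundles. The dual family is a second such extension. By uniqueness, the form extends and stays nondegenerate.
\end{proof}

Put $\cX=\cX'\times\bar Q$. The cocycle $\epsilon$ descends this trivial torsor along the proper surjection $\cX'\to\cX_0'$. We obtain a $\bar Q$-torsor $\cX_0\to\cX_0'$ and a proper map $\Pi:\cX\to\cX_0$. A point of $\cX_0$ is a representation $\bW$ together with a parity. Put
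\[
\cZ=\cX\times_{\cX_0}\cX,\qquad \mathcal K=\Pi_*\C,\qquad \cA=\cA(\nu)=H_*(\cZ)=\Ext^*(\mathcal K,\mathcal K).
\]

Stratify $\cZ$ by the points of $\cX_0$. Each stratum is a quotient of $\fL^a\times\fL^a$, so it has pure homology. Hence $\cA$ is pure, and it is filtered by the homologies of the strata.

Adding a fixed trivial graded orthogonal bundle defines a map $\cX(\nu)\to\cX(\nu')$. It is smooth because $H^1(E)=H^1(\cO)=0$, and $\cZ(\nu)$ is the pullback of $\cZ(\nu')$. The resulting algebra homomorphism
\begin{equation}\label{st}
\mathrm{st}^*:\cA(\nu')\longrightarrow\cA(\nu)
\end{equation}
is surjective. Indeed, it respects the filtrations. On each stratum it restricts the equivariance from $\mathrm O(\bW'^{\,\Gamma})$ to $\mathrm O(\bW^\Gamma)$, where $\bW'$ is $\bW$ with the trivial summand added. These graded isometry groups act trivially on $\fL^a$, and their cohomology rings are generated by Chern classes.

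\subsection{The generation theorem}
Order $\C$ lexicographically by real and imaginary parts. Let $\chi_{i,z}(E)$ be the degree zero part of $\chi_i(E)\otimes\C_z$, and let $H^0_{i,z}$ and $H^1_{i,z}$ be its cohomology groups. By \eqref{dual},
\begin{equation}\label{gdual}
H^1_{i,z}(E)\cong H^0_{i,1-z}(E)^* .
\end{equation}
Let $\fP_{i,z}\subset\cZ$ be the stack of pairs with $E/(E\cap E')\cong\cS_i\otimes\C_z$. As in Lemma \ref{lem:hecke}, it is smooth and its fiber over $E$ is $\mathbb PH^0_{i,z}(E)$. Let $x$ be the first Chern class of its tautological line bundle.

Decompose $\cX=\bigsqcup_m\cX_m$ according to the pair $m=([E],\beta)$, where $[E]$ is the class in graded K-theory. Let $1_m\in\cA$ be the corresponding idempotents. Write $m'<m$ if $[E]-[E']$ is a nonempty sum of classes $[\cS_i\otimes\C_z]-[\cS_i\otimes\C_{-z}]$ with $z>0$. This is a partial order, since the classes $[\cS_i\otimes\C_z]$ are linearly independent.

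Let $\cB\subset\cA$ be the subalgebra generated by
\begin{itemize}
\item the idempotents $1_m$,
\item the Chern classes of the $\chi_{i,z}$ and of the vector bundles $H^0(\Sigma,E)_n$,
\item the classes $x^r\cap[\fP_{i,z}]$.
\end{itemize}

\begin{thm}\label{thm:gen}
We have $\cA=\cB$.
\end{thm}

We record how \eqref{ops} specializes. By the localization formula, its action on $H_*(\fL^a)$ and on $H_*(\tilde\cE^a)$ is the action of the following elements of the completion of $\cA$:
\begin{equation}\label{gops}
\bh_i(u)=\frac{c_i(u+1)}{c_i(u)},\qquad \bb_{i,r}=\theta_i\sum_z\frac{(z+x)^r}{e(N_z)}\cap[\fP_{i,z}].
\end{equation}
Here $c_i(u)=\prod_ze(\chi_{i,z}\otimes\C_{u-z})$, and $N_z$ is the moving part of the relative tangent complex of the second projection. By \eqref{tan}, $e(N_z)$ is an invertible power series in $x$ and the Chern classes of the $\chi_{i,z'}$. So the homogeneous components of \eqref{gops} lie in $\cB$.

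\subsection{Proof of Theorem \ref{thm:gen}}
Let $H^\circ_*$ denote the part of Borel--Moore homology of lowest weight. It has the following standard properties \cite{Del74}, which pass to quotient stacks by finite-dimensional approximation.
\begin{itemize}
\item[(W1)] If $U\subset Y$ is open, then $H^\circ_*(Y\setminus U)\to H^\circ_*(Y)\to H^\circ_*(U)\to0$ is exact.
\item[(W2)] Pushforward along a proper surjection is surjective.
\item[(W3)] Homotopy invariance and the projective bundle formula hold. The kernel of pullback to the frame bundle of a vector bundle is generated by its Chern classes of positive degree.
\end{itemize}

Fix $m$. We regard $\cA1_m=H_*(\cX\times_{\cX_0}\cX_m)$ as living over the second factor $\cX_m$. Its classes can be pulled back along any map from a smooth stack to $\cX_m$. Let $\cX_m^\circ\subset\cX_m$ be the open substack where $H^0_{i,z}=0$ for all $i$ and all $z>0$.

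\subsubsection*{\bf Step 1} \emph{A class in $\cA1_m$ that vanishes over $\cX_m^\circ$ lies in $\sum_{m'<m}\cA1_{m'}\cB$.}

List the pairs $(i,z)$ with $z>0$ for which $H^0_{i,z}$ is not identically zero, in weakly decreasing order of $z$. Let $\cU_t\subset\cX_m$ be the open substack where the first $t$ of these spaces vanish. Thus $\cU_0=\cX_m$, and the last $\cU_t$ is $\cX_m^\circ$.

Let $(i,z)$ be the $t$-th pair, and let $\fP$ be the part of $\fP_{i,z}$ where $E\in\cU_{t-1}$. It maps properly onto $\cU_{t-1}\setminus\cU_t$. Take $(E,E')\in\fP$ and put $U=E\cap E'$. We have $H^0_{i,z+1}(E)=0$ by the choice of order. Since $\Ext^1(\cS_i,\cS_i)=0$, this gives $H^0_{i,z+1}(U)=0$. Since $E'/U=\cS_i\otimes\C_{-z}$ and $-z\ne z+1$, it also gives $H^0_{i,z+1}(E')=0$. By \eqref{gdual}, $H^1_{i,-z}(E')=0$.

So $\fP$ is open in the projective bundle $\mathbb PH^0_{i,-z}$ over an open substack of some $\cX_{m'}$ with $m'<m$. By (W1)--(W3), a class that vanishes over $\cU_t$ agrees over $\cU_{t-1}$ with a sum
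\[
\sum_ra_r*\big(x^r\cap[\fP_{i,-z}]\big),\qquad a_r\in\cA1_{m'}.
\]
Descending induction on $t$ proves the claim.

\subsubsection*{\bf Step 2} \emph{Construction of a Lagrangian subbundle.}

Suppose $\cX_m^\circ\neq\emptyset$. On this stack $H^1_{i,z}=0$ for $z\le0$, by \eqref{gdual}. So each nonzero $H^0_{i,z}$ is a vector bundle, equal to $\chi_{i,z}$. Grade $\cR_i^*$ so that $\chi_i(\cR_i^*)$ has degree zero, and put
\[
F=\bigoplus_{i,z}(\cR_i^*\otimes\C_z)^{\oplus\rk H^0_{i,z}} .
\]
This is the largest admissible extension of a graded representation $\bW_+$. Let $\cE^a$ and $\Delta_a$ be the corresponding objects of Section \ref{sec:split}. Fix a trivial graded bundle $K$ and a map $K^*\to F^*$ that is onto on global sections. Let $\psi_1:F\to K$ be the dual map, which is injective on each fiber. For $E\in\cX_m^\circ$ we make the following choices in turn.

(a) Choose bases of all $H^0_{i,z}(E)$.

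(b) Choose $\phi:F\to E$ inducing the resulting isomorphisms $H^0_{i,z}(E)\cong H^0_{i,z}(F)$. Such maps exist because $\cR_i^*$ is the projective cover of $\cS_i$. They form an affine bundle, since $\Ext^1(F,E)=0$ by \eqref{gg}.

(c) Choose $\psi_2:F\to K^*$ such that $(\phi,\psi_1,\psi_2)$ embeds $F$ as an isotropic subbundle of $\hat E=E\oplus K\oplus K^*$. This is an affine-linear equation on $\psi_2$. It is solvable because $\Hom(F,K^*)\to\Hom(F,F^*)$ is onto. Indeed, the kernel of $K^*\to F^*$ has vanishing $H^1$, and \eqref{gg} applies with $\mathcal G=F^*$.

Put $E_1=F^\perp/F$. The complex $\chi_i(F)$ lives in degree $0$, and $\chi_i(F^*)$ lives in degree $1$. The map $\chi_i(\hat E)\to\chi_i(F)$ is an isomorphism on $H^0$ by (b). By duality, $\chi_i(F^*)\to\chi_i(\hat E)$ is an isomorphism on $H^1$. Hence $\chi_i(E_1)=0$ for all $i$.

Therefore the minimal graded complex of summands of $\cR^*$ that represents $E_1$ contains only trivial bundles. Its differentials vanish along the exceptional curves, and $E_1$ is locally free. So the complex is concentrated in degree zero, and $E_1$ is trivial.

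(d) Choose a splitting of $F^\perp\to E_1$, which exists because $H^1(F)=0$. Then $\hat E$ is the orthogonal sum of $E_1$ and an orthogonal extension of $F^*$ by $F$.

(e) Choose a point of $\cE^a$ and an isomorphism of the corresponding extension with this one. By \eqref{van}, these choices also form an affine bundle.

Let $\mathcal Y$ be the stack of all these choices. It is an iterated affine bundle over a frame bundle over $\cX^\circ_m$. Let $\nu'$ be the Hilbert function of $\hat E$. By construction, the map $\mathcal Y\to\cX(\nu')$ given by $\hat E$ factors through
\[
j:\cE^a\times B\Aut(E_1)\longrightarrow\cX(\nu').
\]

Let $\mathfrak n_m\subset\cB$ be the span of the Chern classes of positive degree of the $\chi_{i,z}$ on $\cX_m$. By (W1), (W3) and Step 1, for $c\in\cA(\nu')1_m$ we have
\begin{equation}\label{key}
j^*c=0\quad\Longrightarrow\quad \mathrm{st}^*c\in\cA\,\mathfrak n_m+\sum_{m'<m}\cA1_{m'}\cB .
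\end{equation}

\subsubsection*{\bf Step 3} \emph{Conclusion.}

The pullback of $\cZ(\nu')$ along $j$ is $\tilde\cE^a\times B\Aut(E_1)$. Its homology is $\Delta_a\otimes H^*(B\Aut(E_1))$. The second factor is generated by the Chern classes of the bundles $H^0(\Sigma,E_1)_n$. These are pulled back from the Chern classes of $H^0(\Sigma,\hat E)_n$.

For $b$ in the subalgebra generated by the remaining generators of $\cB$, we have $j^*(b1_m)=b[\cE^a]\otimes1$. So Proposition \ref{prop:split}(2) and \eqref{gops} show that $j^*$ maps $\cB(\nu')1_m$ onto this homology. Since \eqref{st} is surjective and maps $\cB(\nu')$ into $\cB$, the implication \eqref{key} gives
\[
\cA1_m=\cB1_m+\cA\,\mathfrak n_m+\sum_{m'<m}\cA1_{m'}\cB .
\]
If $\cX_m^\circ$ is empty, this holds by Step 1 alone. There are finitely many $m$, and cohomological degrees in $\cA$ are bounded below. Induction on $m$ and on the degree gives $\cA1_m=\cB1_m$.\qed

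\section{Simple modules}\label{sec:simple}
\subsection{Classification and multiplicities}
A \emph{parameter} $\bW$ is a graded orthogonal representation $(W,a)$ of $\Gamma$ with $W^\Gamma=0$ and $\fL\ne\emptyset$, together with a parity. Parameters are taken up to isomorphism. After adding trivial representations, $\bW$ defines a point $i_\bW$ of some $\cX_0(\nu)$, and every point arises in this way.

Let $A(\bW)$ be the component group of the group of graded automorphisms of $W$ that preserve the form and the parity. It is an elementary abelian $2$-group, because the graded isometry group is a product of general linear, symplectic and orthogonal groups. A character $\rho$ of $A(\bW)$ defines an intersection complex $\IC(\bW,\rho)$ on $\cX_0$.

By Lemma \ref{lem:proper}, the decomposition theorem \cite{BL94} applies. Up to shifts,
\begin{equation}\label{dec}
\mathcal K\cong\bigoplus_{\bW,\rho}L(\bW,\rho)\otimes\IC(\bW,\rho).
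\end{equation}
By \cite[\S8.6]{CG97}, the nonzero $L(\bW,\rho)$ are the distinct simple modules of the completion of $\cA$. The \emph{standard module} is $M(\bW)=H_*(\fL^a)=H^*(i_\bW^!\mathcal K)$.

The module $L(\bW,\rho)$ is the simple module on which the stratum $\bW$ is the first to act nontrivially in the filtration of $\cA$, with $\rho$ recording the action of $A(\bW)$. Since \eqref{st} is surjective and respects the filtrations, this module does not depend on $\nu$.

\begin{thm}\label{thm:simple}
\begin{enumerate}
\item The operators \eqref{gops} make each nonzero $L(\bW,\rho)$ a simple graded $\Yi$-module. These modules are pairwise non-isomorphic.
\item They are exactly the graded composition factors of restrictions of finite-dimensional $\Y$-modules.
\item For every character $\rho$ of $A(\bW)$, the isotypic part $M(\bW)_\rho$ is a graded $\Yi$-module. If $L(\bW',\rho')\neq0$, then
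\[
[M(\bW)_\rho:L(\bW',\rho')]=\sum_k\dim H^k\big(i_\bW^!\IC(\bW',\rho')\big)_\rho .
\]
\item For $\bW=\bW_+\oplus\bW_+^*$, the module $M(\bW)$ has the same composition factors as the restriction of the standard $\Y$-module attached to $\bW_+$.
\item The subspace $1_mL(\bW,\rho)$ is the generalized eigenspace in degree $\beta$ on which $h_i(u)$ has eigenvalue
\begin{equation}\label{eig}
\prod_z\Big(\frac{u-z+1}{u-z}\Big)^{\rk\chi_{i,z}}.
\end{equation}
Its dimension is the total multiplicity of $\IC(\bW,\rho)$ in $\Pi_*\C_{\cX_m}$. This gives the boundary $q$-character of $L(\bW,\rho)$.
\end{enumerate}
\end{thm}

We first prove two lemmas.

\begin{lem}\label{lem:image}
On a finite direct sum of simple $\cA$-modules, the operators \eqref{gops} and the projections onto the $\bar Q$-graded pieces generate the image of $\cA$.
\end{lem}
\begin{proof}
Let $\mathcal D$ be the algebra they generate. By Theorem \ref{thm:gen}, it suffices to show that $\mathcal D$ contains the images of the generators of $\cB$. The Chern classes of positive degree of $H^0(\Sigma,E)_n$ come from $\cX_0$, so they act by zero.

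The series $\bh_i(u)$ has the single eigenvalue \eqref{eig} on the image of $1_m$. This eigenvalue determines the ranks of the $\chi_{i,z}$. These ranks are the coefficients of the classes $[\cR_i^*\otimes\C_z]$ in $[E]$. The remaining coefficients, those of the trivial line bundles, are then fixed by $\nu$. So $1_m\in\mathcal D$.

The coefficients of $\bh_i(u)$ determine those of $c_i(u)$ recursively. The logarithmic derivative of $c_i(u)$ is a rational function whose polar coefficients at $u=z$ are the components of the Chern character of $\chi_{i,z}$, up to nonzero constants. So the Chern classes of $\chi_{i,z}$ lie in $\mathcal D$.

Finally, the idempotents $1_m$ separate the terms of $\bb_{i,r}$ with different $z$. Since $e(N_z)$ is an invertible series in $x$ and classes already in $\mathcal D$, we obtain all $x^r\cap[\fP_{i,z}]$.
\end{proof}

\begin{lem}\label{lem:quot}
Every simple $\cA$-module $L$ is a graded $\Yi$-module, and it is a quotient of some $\Delta_a$, up to a shift of degree.
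\end{lem}
\begin{proof}
Choose $m$ minimal with $1_mL\ne0$. By Step 1, $\cX_m^\circ$ is nonempty. The elements of $\mathfrak n_m$ commute and act nilpotently, so they kill some nonzero $v\in1_mL$. Let $\Delta_a$ be the module attached to $m$ in Step 2.

Let $f$ be a noncommutative polynomial in the operators \eqref{gops} and the graded projections, and suppose $f[\cE^a]=0$ in $\Delta_a$. Then every homogeneous component of $f1_m\in\cA(\nu')$ is killed by $j^*$. By \eqref{key} and the choice of $m$ and $v$, we get $fv=0$.

By Proposition \ref{prop:split}(2), the rule $f[\cE^a]\mapsto fv$ therefore defines a map $\Delta_a\to L$ that intertwines all the operators. It is onto by Lemma \ref{lem:image}. The relations of $\Yi$ hold on $\Delta_a$, so they hold on $L$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:action}}\label{sec:pfA}
Choose $a\in\mathfrak t$ so that no nonzero weight of $T$ on $\mathfrak{so}(W)$ takes a value in $\frac12\mathbb Z$. Such $a$ are Zariski dense. The space $H^1(\C^2\setminus0,\cO)$ lies in negative half-integer degrees. So $H^1(\Sigma^\circ,\mathfrak{so}(\cF_\bW))$ vanishes in degree zero, and $\bW$ is an open point of $\cX_0$.

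By \eqref{dec}, $\HH(\fL)_a=M(\bW)$ is then a direct sum of simple $\cA$-modules. The relations of $\Yi$ hold on it by Lemma \ref{lem:quot}. Since $\HH(\fL)$ is free, they hold on $\HH(\fL)$. By the localization theorem, $\HH(Z)/\mathrm{torsion}$ acts faithfully on $\HH(\fL)_\loc$. This proves (1).

The relations \eqref{serre} for the classes $\theta_i[\fP_i]$ are homogeneous of degree zero. By (1) and freeness, they hold on $H_*^{T\times\C^*}(\fL)$, and hence on $H_*(\fL)$, for every $W$.

Now take any $y\in X_0$. On the punctured formal neighborhood of the exceptional curves, the orthogonal bundle defined by $y$ is isomorphic to $\cF_{W'}$ for some orthogonal representation $W'$. This identifies the fiber of $X$ over $y$ with the central fiber for $W'$. The identification preserves $\epsilon$, the Hecke correspondences and their relative obstruction theories. So \eqref{serre} holds on the homology of every fiber.

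The variety $Z$ lies in the Lagrangian Steinberg variety of $\fM(W)$, so it is isotropic, and $X\to X_0$ is semismall. Hence $H_{\mathrm{top}}(Z)$ is the endomorphism algebra of the semisimple perverse sheaf $\pi_*\C_X[\dim X]$ \cite[\S8.9]{CG97}. It therefore acts faithfully on the sum of the homologies of the fibers. This proves (2).\qed

\subsection{Proof of Theorem \ref{thm:simple}}
By Lemmas \ref{lem:image} and \ref{lem:quot}, each nonzero $L(\bW,\rho)$ is a simple graded $\Yi$-module. Lemma \ref{lem:image} also shows that two of them with the same $\nu$ are isomorphic only if their labels agree.

Suppose $L(\bW,\rho)\cong L(\bW',\rho')$ for arbitrary parameters. Then they share an eigenvalue \eqref{eig}. So there are bundles over $\bW$ and $\bW'$ whose classes differ by a self-dual combination of trivial line bundles. After adding trivial orthogonal bundles, the two parameters lie in the same $\cX_0(\nu)$. This proves (1). Part (5) follows from \eqref{dec} and the proof of Lemma \ref{lem:image}.

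By Theorem \ref{thm:action}, $M(\bW)=\HH(\fL)_a$ is a graded $\Yi$-module, and $A(\bW)$ commutes with the action. Applying $i_\bW^!$ to \eqref{dec} gives the multiplicities in (3) over $\cA$, as in \cite[\S8.6]{CG97}. By (1), a composition series over $\cA$ is also one over $\Yi$. This proves (3). Part (4) is Proposition \ref{prop:split}(3).

It remains to prove (2). By Lemma \ref{lem:quot} and Proposition \ref{prop:split}(3), every nonzero $L(\bW,\rho)$ occurs in the restriction of a standard $\Y$-module. Conversely, every finite-dimensional simple $\Y$-module is a quotient of a standard module. By (3) and (4), the composition factors of its restriction are among the $L(\bW,\rho)$.\qed

\end{document}
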